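\documentclass{amsart}

\usepackage{amssymb,mathtools,enumitem,hyperref}
\hypersetup{colorlinks,linkcolor={blue},citecolor={blue},urlcolor={blue}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\oF}{\overline{\mathbb{F}}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\lperp}[1]{{}^{\perp}\!#1}

\begin{document}

\title[Higher Markoff equations]{Higher Markoff equations and mutation equivalence over $\bF_p$}
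\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The braid group acts by mutation on upper unitriangular $n\times n$ matrices, known as Stokes matrices. For $n=3$ this is the familiar action on the Markoff surfaces $x^2+y^2+z^2-xyz=\kappa$, whose orbits modulo large primes were recently classified. We prove strong approximation for every $n$. If $p$ exceeds an absolute constant, two Stokes matrices over $\bF_p$ are mutation equivalent exactly when they are congruent, apart from three explicit kinds of exception. Indeed, the transitivity conjecture of Bondal--Polishchuk and Gorodentsev for exceptional bases holds over $\bF_p$ with those exceptions. We deduce a Clebsch--Hurwitz theorem for finite orthogonal groups: in every dimension $d\geq 3$ and every length, a tuple of conjugate reflections that generates a group containing $\Omega_d(\bF_p)$ is determined up to Hurwitz equivalence by its product.
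\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results} Let $\chi$ be a bilinear form, not assumed symmetric, and put $(x,y)=\chi(x,y)+\chi(y,x)$. A basis $(e_1,\dots,e_n)$ is \emph{exceptional} if $\chi(e_i,e_i)=1$ for all $i$ and $\chi(e_j,e_i)=0$ for all $j>i$. Its \emph{rank} is the rank of the symmetric form $(\,\cdot\,,\cdot\,)$. Here is our main theorem.

\begin{theorem}\label{thm:main}There is an absolute constant $p_0$ with the following property. Let $p>p_0$ be prime, let $n$ be arbitrary, and let $\chi$ be a bilinear form on $\bF_p^n$. Any two exceptional bases are connected by a sequence of sign changes $e_i\mapsto -e_i$ and mutations
\begin{equation}\label{eq:mutation}(\dots,e_i,e_{i+1},\dots)\mapsto(\dots,e_{i+1}-\chi(e_i,e_{i+1})e_i,\,e_i,\dots),\end{equation}
provided neither basis is
\begin{enumerate}
\item of rank at most $2$,
\item \emph{decomposable}, meaning that the graph with an edge $ij$ whenever $(e_i,e_j)\neq 0$ is disconnected,
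\item or of \emph{Coxeter type}, meaning that there are Euclidean vectors $r_1,\dots,r_n$ of squared length $2$ whose reflections generate a finite group, and a homomorphism from the ring generated by the $r_i\cdot r_j$ to $\bF_p$ that sends each $r_i\cdot r_j$ to $(e_i,e_j)$.
\end{enumerate}
\end{theorem}

We call an exceptional basis \emph{large} if it falls under none of (1--3), and we call two bases \emph{equivalent} if mutations, their inverses and sign changes connect them. Equivalence preserves each of (1--3), so no basis on the list belongs to the orbit of a large one. The theorem says nothing about small primes or about finite fields that are not prime.

The \emph{Stokes matrix} of an exceptional basis is the upper unitriangular matrix $S=[\chi(e_i,e_j)]$. Mutations and sign changes act on such matrices by polynomial maps, and the terms just introduced apply to them. The action preserves the congruence class $\{P^TSP: P\text{ invertible}\}$. It therefore permutes the solutions of the \emph{higher Markoff equations}
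\begin{equation}\label{eq:markoff}\det(tS-S^T)=f(t)\end{equation}
for any fixed polynomial $f$. When $n=3$ and the entries above the diagonal are $x,y,z$, the left side is $(t-1)((t-1)^2+\kappa t)$ with
\begin{equation}\label{eq:kappa}\kappa=x^2+y^2+z^2-xyz.\end{equation}

\begin{corollary}\label{cor:strong}Let $p>p_0$ be prime.
\begin{enumerate}
\item Two large Stokes matrices over $\bF_p$ are equivalent if and only if they are congruent.
\item If $f\in\bF_p[t]$ is separable, all large solutions of \eqref{eq:markoff} are equivalent.
\item If an integral Stokes matrix $S$ is large modulo $p$, then every large Stokes matrix over $\bF_p$ congruent to $S\bmod p$ lifts to an integral Stokes matrix in the orbit of $S$.
\end{enumerate}
\end{corollary}

For $n=3$, transitivity on solutions has a long history. Baragar conjectured it for $\kappa=0$ \cite{Bar}, and McCullough and Wanderley conjectured it for all $\kappa\neq 4$ \cite{MW}. The case $\kappa=0$ was proved for large primes by Bourgain, Gamburd and Sarnak \cite{BGS} together with Chen \cite{Che24}, and for every prime $p\geq5$ by Jabara \cite{Jab}. Martin treated all $\kappa\neq4$ when $24{,}504{,}480\nmid p^2-1$ \cite{Mar}. Kingsbury-Neuschotz \cite{KN} and Chen \cite{Che26} then treated all large primes, and Jiang made the threshold explicit \cite{Jia}. This classification, quoted as Theorem \ref{thm:MW}, is the deepest input to our proof. We know of no earlier classification for any $n\geq 4$. Theorem \ref{thm:main} goes beyond it even for $n=3$, because it concerns the bases themselves, and bases that differ by an isometry of $\chi$ share a Stokes matrix.

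Our second theorem is about tuples in classical groups. Two tuples are \emph{Hurwitz equivalent} if they are connected by the moves $(g_i,g_{i+1})\mapsto(g_ig_{i+1}g_i^{-1},g_i)$ and their inverses. Given a form $\langle\,\cdot\,,\cdot\,\rangle$, write
\begin{equation}\label{eq:t_v}t_v(x)=x-\langle v,x\rangle v.\end{equation}

\begin{theorem}\label{thm:hurwitz}Let $p>p_0$ be prime, and let $L$ be a finite-dimensional $\bF_p$-space with a nondegenerate bilinear form $\langle\,\cdot\,,\cdot\,\rangle$.
\begin{enumerate}
\item Suppose the form is symmetric and $\dim L\geq 3$. Fix a conjugacy class of reflections in $\operatorname{O}(L)$. Two $n$-tuples from this class, each generating a group that contains $\Omega(L)$, are Hurwitz equivalent if and only if their products agree.
\item Suppose the form is alternating. Consider tuples of transvections $(t_{v_1},\dots,t_{v_n})$ such that the $v_i$ span $L$ and the Stokes matrix with entries $\langle v_i,v_j\rangle$, $i<j$, is large. Two such $n$-tuples are Hurwitz equivalent if and only if their products agree.
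\end{enumerate}
\end{theorem}

Section \ref{sec:2} derives Corollary \ref{cor:strong} and Theorem \ref{thm:hurwitz} from Theorem \ref{thm:main}. Section \ref{sec:3} lays out the plan for Theorem \ref{thm:main}, whose proof occupies Sections \ref{sec:4}--\ref{sec:7}.

\subsection{Background} Equation \eqref{eq:markoff} appears in the classification of supersymmetric field theories by Cecotti and Vafa \cite{CV} and in Dubrovin's theory of Frobenius manifolds \cite{Dub}. In algebraic geometry, $\chi$ is the Euler form on a Grothendieck group and exceptional bases come from full exceptional collections. Bondal and Polishchuk conjectured that mutations and shifts are transitive on such collections \cite{BP}, and Gorodentsev studied the corresponding conjecture for exceptional bases of $K_0(\bP^{n-1})$ up to isometry \cite{Gor}. For $\bP^2$ the latter is Markoff's descent, and for $\bP^3$ it is due to Nogin \cite{Nog}. For general triangulated categories the conjecture is false \cite{CHS}. Fan and Whang studied integral orbits for $n=4$ by relating \eqref{eq:markoff} to the character variety of a two-holed torus \cite{FW}.

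Theorem \ref{thm:main} answers the transitivity question after reduction modulo a large prime. As an example, take the basis $\cO,\cO(1),\dots,\cO(n-1)$ of $K_0(\bP^{n-1})$ with $n\geq 3$. Its consecutive entries equal $n$, and its first three vectors have $\kappa=\frac14n^2(9-n^2)\neq 4$. By Lemma \ref{lem:coxeter} below, it is large modulo all but finitely many $p$. For those $p>p_0$, every large basis of $K_0(\bP^{n-1})\otimes\bF_p$ comes from a full exceptional collection.

The model for Theorem \ref{thm:hurwitz} is the theorem of Clebsch and Hurwitz that a tuple of transpositions generating $S_d$ is determined up to equivalence by its length and product; see \cite{Klu}. Hurwitz classes describe connected components of moduli spaces of branched covers. The Conway--Parker theorem \cite[Appendix]{FV} determines them for a fixed group once the number of branch points is large in terms of that group. With the number of branch points fixed, there is usually not even a conjecture, as Chen points out in \cite[Section 1.1]{Che26}. Theorem \ref{thm:hurwitz} imposes no relation among $n$, $\dim L$ and $p$.

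\section{From exceptional bases to Hurwitz classes}\label{sec:2}

We start with a standard identity, valid over any field.

\begin{lemma}\label{lem:c}Let $E=(e_1,\dots,e_n)$ be an exceptional basis, let $\epsilon=\pm1$, and put $\langle x,y\rangle=\chi(x,y)+\epsilon\chi(y,x)$. Then $c=t_{e_1}\cdots t_{e_n}$ satisfies
\begin{equation}\label{eq:c}\chi(y,cx)=-\epsilon\chi(x,y),\qquad\text{equivalently}\qquad\chi(y,(1-c)x)=\langle y,x\rangle.\end{equation}
In particular, $c$ is an isometry of $\chi$ that does not depend on $E$. If $\epsilon=1$, then $cE$ is equivalent to $E$.\end{lemma}

\begin{proof}Put $x_{n+1}=x$ and $x_j=t_{e_j}x_{j+1}$. Then $cx-x_j$ is a combination of the $e_i$ with $i<j$, and $x_{j+1}-x$ is a combination of those with $i>j$. Hence
\[\chi(e_j,cx)=\chi(e_j,x_j)=\chi(e_j,x_{j+1})-\langle e_j,x_{j+1}\rangle=-\epsilon\chi(x_{j+1},e_j)=-\epsilon\chi(x,e_j).\]
If $\epsilon=1$, mutating $e_n$ to the front produces $(-ce_n,e_1,\dots,e_{n-1})$. Doing this $n$ times produces $-cE$.\end{proof}

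Except in Proposition \ref{prop:unique} and the proof of Theorem \ref{thm:hurwitz}, the symbols $c$ and $t_v$ refer to $\epsilon=1$.

\begin{notation}In an algebraically closed field, let $\cT_m$ be the set of $\zeta+\zeta^{-1}$ with $\zeta^{2k}=1$ for some $1\leq k\leq m$. Thus $\cT_5$ consists of the roots, at most eleven in number, of $t(t^2-1)(t^2-2)(t^2-4)(t^4-3t^2+1)$.\end{notation}

\begin{lemma}\label{lem:coxeter}Let $E$ be an indecomposable exceptional basis over $\bF_p$ of rank at least $3$. If $E$ is of Coxeter type, then $(ge_i,e_j)\in\cT_5$ for all $i,j$ and all $g$ in the group generated by the $t_{e_k}$. In particular, $E$ is large if some entry of its Stokes matrix lies outside $\cT_5$.\end{lemma}

\begin{proof}The finite reflection group attached to $r_1,\dots,r_n$ is irreducible of rank at least $3$. By the classification of such groups, a product of two of its reflections has order at most $5$. So any two of its roots, scaled to squared length $2$, have inner product in $\cT_5$. The element $(ge_i,e_j)$ is the image of one such inner product, since both are given by the same integer polynomial in the entries of the Gram matrix.\end{proof}

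Now let $L$ be an $\bF_p$-space, $p$ odd, with a nondegenerate form satisfying $\langle b,a\rangle=\epsilon\langle a,b\rangle$. Let $v_1,\dots,v_n$ span $L$, with $\langle v_i,v_i\rangle=1+\epsilon$. Give $V=\bF_p^n$ the form $\chi$ for which the standard basis is exceptional and $\chi(e_i,e_j)=\langle v_i,v_j\rangle$ for $i<j$. The surjection $\pi:V\to L$ with $\pi e_i=v_i$ satisfies
\begin{equation}\label{eq:pi}\langle\pi x,\pi y\rangle=\chi(x,y)+\epsilon\chi(y,x).\end{equation}
The next proposition is in the spirit of Wall's parametrization of isometries by bilinear forms \cite{Wal}.

\begin{proposition}\label{prop:unique}Suppose two such $n$-tuples give the same product $g=t_{v_1}\cdots t_{v_n}$, and let $(V,\chi,\pi)$ and $(V',\chi',\pi')$ be their data. Then there is an isometry $\phi:(V',\chi')\to(V,\chi)$ with $\pi\phi=\pi'$.\end{proposition}

\begin{proof}Define an injection $\iota:L\to V$ by $\chi(y,\iota a)=\langle\pi y,a\rangle$. By \eqref{eq:c} we have $\iota\pi=1-c$, and since $\pi c=g\pi$ it follows that $\pi\iota=1-g$. Together with \eqref{eq:pi}, this gives
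\begin{equation}\label{eq:iota}\chi(y,\iota a)=\langle\pi y,a\rangle\quad\text{and}\quad\chi(\iota a,y)=\langle(1-g)a,\pi y\rangle-\epsilon\langle\pi y,a\rangle.\end{equation}

Let $R=\ker\pi$ and $N=\ker(1-g)$. For $r\in R$ we have $\chi(r,x)=-\epsilon\chi(x,r)$, and a dimension count shows $\iota L=\{x:\chi(R,x)=0\}$. So $\chi|_R$ is symmetric or alternating, with radical $R\cap\iota L=\iota N$. Choose a complement $R_1$ to $\iota N$ in $R$. Then $V=R_1\oplus V_1$, where $V_1$ is the two-sided orthogonal complement of $R_1$. The space $V_1$ contains $\iota L$, and $\pi$ maps it onto $L$ with kernel $\iota N$.

Fix a complement $M$ to $(1-g)L$ in $L$, the same for both tuples. It is paired perfectly with $N$. For any linear lift $s:M\to V_1$ we have $V_1=\iota L\oplus sM$. The form $\beta(a,b)=\chi(sa,sb)-\frac12\langle a,b\rangle$ on $M$ satisfies $\beta(a,b)=-\epsilon\beta(b,a)$. Replacing $s$ with $s+\iota h$, where $h:M\to N$ is linear, adds $\langle a,hb\rangle-\epsilon\langle b,ha\rangle$ to $\beta(a,b)$. The choice $\langle a,hb\rangle=-\frac12\beta(a,b)$ therefore makes $\beta$ vanish. Now \eqref{eq:iota} and $\chi(sa,sb)=\frac12\langle a,b\rangle$ describe $\chi$ and $\pi$ on $V_1$ in terms of $g$ alone.

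It remains to compare $R_1$ with its counterpart $R_1'$. Their dimensions agree. So do their discriminants, because $\chi$ and $\chi'$ both have determinant $1$. Over $\bF_p$ this makes them isometric.\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hurwitz}, assuming Theorem \ref{thm:main}]Hurwitz moves preserve the product. For the converse in (1), rescale the form so that the given class consists of the $t_v$ with $\langle v,v\rangle=2$. Since $\Omega(L)$ is irreducible, the vectors $v_i$ of either tuple span $L$, and the associated basis is indecomposable of rank $\dim L\geq 3$. Moreover $\Omega(L)$ is transitive on the vectors $v$ with $\langle v,v\rangle=2$, and $\langle v,v_1\rangle$ takes every value in $\bF_p$ on those vectors. So the basis is large by Lemma \ref{lem:coxeter}. In (2) it is large by hypothesis.

In both cases, Proposition \ref{prop:unique} realizes the two tuples of vectors as the images under $\pi$ of two large bases of a single space. These bases are equivalent. Under $e\mapsto t_{\pi e}$, a mutation becomes a Hurwitz move and a sign change has no effect.\end{proof}

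\begin{proof}[Proof of Corollary \ref{cor:strong}, assuming Theorem \ref{thm:main}]If $S'=P^TSP$, the columns of $P$ form an exceptional basis for $\chi(x,y)=x^TSy$ with Stokes matrix $S'$. This gives (1), and (3) follows because mutation commutes with reduction.

For (2) we show that any two solutions are congruent. The operator $-c=S^{-1}S^T$ has characteristic polynomial $f$. So we may view both forms $\chi,\chi'$ on $A=\bF_p[t]/(f)$, with $-c$ acting as $t$ for each. Write $a\mapsto\bar a$ for the involution $t\mapsto t^{-1}$ of $A$. Since $t$ is an isometry of both forms, $\chi'(x,y)=\chi(ax,y)$ for some $a\in A^\times$, and \eqref{eq:c} forces $a=\bar a$. It suffices to solve $a=b\bar b$. This is possible on each pair of field factors exchanged by the involution, and on each factor where the involution acts nontrivially. A factor with $t=-1$ would lie in the kernel of $\chi$, so none occurs. Finally, $\det\chi'/\det\chi$ is the norm of $a$ and is a square, as is the norm of any $b\bar b$. Hence $a$ is a square in the factor with $t=1$, if there is one.\end{proof}

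\section{Overview of the proof}\label{sec:3}

\subsection{Definitions} From here on $V$ is an $n$-dimensional space with a nondegenerate bilinear form $\chi$. Outside Section \ref{sec:4} the field is $\bF_p$. We assume throughout that $p$ is sufficiently large, and all thresholds and implied constants are absolute. In particular they do not depend on $n$. The words \emph{orthogonal}, \emph{rank} and \emph{radical} refer to the symmetric form $(\,\cdot\,,\cdot\,)$. The \emph{entries} of a basis are those of its Stokes matrix.

\begin{notation}Put $\omega(x,y)=\chi(x,y)-\chi(y,x)$. A \emph{unit vector} is a vector $v$ with $\chi(v,v)=1$. For such $v$, let
\[v^\perp=\{x:\chi(v,x)=0\}\quad\text{and}\quad\lperp{v}=\{x:\chi(x,v)=0\}.\]\end{notation}

An exceptional basis ending in $v$ has the form $(F,v)$, where $F$ is an exceptional basis of $v^\perp$. One beginning with $v$ has the form $(v,F)$, where $F$ is an exceptional basis of $\lperp{v}$. Three observations will be used without further comment.
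\begin{enumerate}[label=(\alph*)]
\item The inverse of \eqref{eq:mutation} is $(e,f)\mapsto(f,e-\chi(e,f)f)$. So any subsequence of an exceptional basis can be moved, unchanged, to either end, and then mutated there.
\item The map $t_v$ is a $\chi$-isometry from $\lperp{v}$ onto $v^\perp$ that negates $(v,\cdot\,)$, and $(v,F)$ is equivalent to $(t_vF,v)$.
\item Transposing $\chi$ and reversing all bases preserves equivalence and largeness, while it exchanges $v^\perp$ and $\lperp{v}$.
\end{enumerate}

\begin{definition}\label{def:admissible}Suppose $\det\chi$ is a square. If $n\geq 3$, call $V$ \emph{admissible} when its rank is at least $3$ and $\omega\neq0$. If $n=2$, call $V$ \emph{admissible} when $\omega(w_1,w_2)\notin\cT_5$ for a basis $w_1,w_2$ in which $\det\chi=1$. (This value is well defined up to sign.)\end{definition}

\begin{definition}Let $V$ be admissible with $n\geq3$. A unit vector $v$ is \emph{good} if $v^\perp$ is admissible and $v$ is not orthogonal to $v^\perp$.\end{definition}

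By (b), using $\lperp{v}$ in place of $v^\perp$ gives the same notion. A space with a large basis is admissible.

\subsection{Strategy} We argue by induction on $n$, as in the usual proof of Hurwitz transitivity for Coxeter elements \cite[Section 1.6]{Bes}. Suppose Theorem \ref{thm:main} holds in dimension $n-1$. Then a good vector $v$ singles out one orbit $\cO(v)$, which contains $(F,v)$ for every large basis $F$ of $v^\perp$. We must show that every large basis lies in some $\cO(v)$ and that $\cO(v)$ does not depend on $v$.

For the second point, hold $v$ fixed and use the induction hypothesis to make the first basis vector an almost arbitrary unit vector $u\in v^\perp$. Then hold $u$ fixed and make the last vector an almost arbitrary unit vector of $\lperp{u}$. These two steps reach all but a fraction $O(1/p)$ of the unit vectors in $V$, so any two orbits meet. The work is divided as follows.
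\begin{enumerate}[leftmargin=6em]
\item[Section \ref{sec:4}:] An orbit whose entries all lie in $\cT_{50}$ is of Coxeter type (Corollary \ref{cor:small}).
\item[Section \ref{sec:5}:] Theorem \ref{thm:main} holds for $n=3$ (Proposition \ref{prop:three}).
\item[Section \ref{sec:6}:] A large basis with $n\geq4$ is equivalent to one whose first $n-1$ vectors form a large basis of their span (Corollary \ref{cor:drop}).
\item[Section \ref{sec:7}:] The orbit $\cO(v)$ does not depend on $v$.
\end{enumerate}

\section{Orbits of Coxeter type}\label{sec:4}

In characteristic zero, the link between finite braid orbits and finite reflection groups was found by Dubrovin and Mazzocco for $n=3$ \cite{DM} and studied for general $n$ by Stefanov \cite{Ste}; see also Michel \cite{Mic}. We give a direct proof of the statement we need.

\begin{proposition}\label{prop:psd}Let $E$ be an exceptional basis of a real space $V$. Suppose the bases equivalent to $E$ have only finitely many Stokes matrices, all with entries in $[-2,2]$. Then $(\,\cdot\,,\cdot\,)$ is positive semidefinite.\end{proposition}

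\begin{proof}We use induction on $n$, the case $n=1$ being trivial. Let $\Phi$ be the set of vectors that occur in bases equivalent to $E$. By induction, $v^\perp$ is positive semidefinite for every $v\in\Phi$. Suppose that $V$ is not.

A nonzero vector $r$ in the radical would lie outside $v^\perp$ for some $v\in\Phi$, and then $V=v^\perp\oplus\bR r$ would be positive semidefinite. So the radical is zero, and we may define $v^*$ by $(v^*,x)=\chi(v,x)$ for all $x\in V$. The orthogonal complement of $v^*$ is $v^\perp$. Therefore
\[a(v)\coloneqq-(v^*,v^*)\geq0\quad\text{for all }v\in\Phi.\]
This number can be computed from the Stokes matrix of a basis containing $v$, so it takes finitely many values. Choose $v$ to minimize it, and choose a basis $(F,v)$ equivalent to $E$. Put $U=v^\perp$, and let $c$ be the operator of Lemma \ref{lem:c} for $U$. By that lemma,
\begin{equation}\label{eq:bounded}c^ke\in\Phi\quad\text{and}\quad|(c^ke,v)|\leq2\qquad\text{for all }e\in F,\ k\in\bZ.\end{equation}

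Suppose $a(v)=0$. Then the radical of $U$ is $\bR v^*$. Since $(v^*,v)=1$, the form $(x,x)+(x,v)^2$ is positive definite on $U$. By \eqref{eq:bounded} the powers of $c$ are bounded, so $U=\ker(1-c)\oplus(1-c)U$. By \eqref{eq:c}, we have $\ker(1-c)=\bR v^*$ and $\chi(v^*,(1-c)U)=0$. As $\chi(v^*,v^*)=0$ too, $\chi$ is degenerate on $U$. This is impossible.

Suppose $a(v)>0$. Then $U$ is positive definite. Let $x$ be the orthogonal projection of $v$ to $U$. For $u\in\Phi\cap U$, define $u^\sharp\in U$ by $(u^\sharp,y)=\chi(u,y)$ for all $y\in U$. Then $u^*=u^\sharp+\lambda v^*$ for some $\lambda\in\bR$. Pairing with $v$ and using $\chi(u,v)=(u,v)=(u,x)$, we find
\[\lambda=(u,x)-\chi(u,x)=\chi(x,u).\]
Since $a(u)=\lambda^2a(v)-(u^\sharp,u^\sharp)$ and $u^\sharp\neq0$, minimality forces $|\lambda|>1$. Apply this to $u=c^ke$ for a fixed $e\in F$, and call the resulting numbers $\lambda_k$. By \eqref{eq:c} and \eqref{eq:bounded},
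\[|\lambda_k-\lambda_{k+1}|=|(x,c^ke)|\leq2.\]
So the $\lambda_k$ all have the same sign, and their partial sums are unbounded. But $c$ is an orthogonal transformation of $U$ with $1-c$ invertible, so the partial sums of the vectors $c^ke$ are bounded. This contradiction finishes the proof.\end{proof}

\begin{corollary}\label{cor:small}Let $E$ be an exceptional basis over $\bF_p$. If every basis equivalent to $E$ has all its entries in $\cT_{50}$, then $E$ is of Coxeter type.\end{corollary}

\begin{proof}Fix a homomorphism from the algebraic integers to $\oF_p$. It maps $\cT_{50}(\bC)$ onto $\cT_{50}(\oF_p)$. There are finitely many nonzero numbers $a_1-a_2a_3-a_4$ with $a_i\in\cT_{50}(\bC)$, and for large $p$ none of them maps to $0$. Taking $a_2=0$, we see that each Stokes matrix in the orbit has a unique lift with entries in $\cT_{50}(\bC)$. After a mutation or sign change, every entry has the form $\pm a_1$ or $a_1-a_2a_3$ in terms of the old entries. So lifting commutes with these operations.

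Thus the lifted Stokes matrix $S$ of $E$ satisfies the hypotheses of Proposition \ref{prop:psd}, and so does each Galois conjugate of $S$. Let $K$ be the totally real field generated by its entries. The form $S+S^T$ is totally positive definite on the quotient of $K^n$ by its radical. The reflections in the images of the standard basis vectors preserve this form and the image of $\cO_K^n$. They therefore generate a finite group.\end{proof}

\section{Dimension three}\label{sec:5}

Let $n=3$, and record a Stokes matrix as the triple $(x,y,z)=(S_{12},S_{13},S_{23})$. With $\kappa$ as in \eqref{eq:kappa}, we have $\det(S+S^T)=2(4-\kappa)$. So $\kappa$ depends only on $\chi$, and the rank is $3$ exactly when $\kappa\neq4$. The triple is decomposable exactly when two of its coordinates vanish.

Composing each mutation with a sign change gives the moves
\begin{align*}
\rho_1(e_1,e_2,e_3)&=(xe_1-e_2,e_1,e_3), & \rho_1(x,y,z)&=(x,xy-z,y),\\
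\rho_2(e_1,e_2,e_3)&=(e_1,ze_2-e_3,e_2), & \rho_2(x,y,z)&=(xz-y,x,z).
\end{align*}
Both are changes of basis of determinant $1$.

Call $x\in\bF_p$ \emph{primitive} if $x^2\neq\kappa$ and $x=\zeta+\zeta^{-1}$ for a generator $\zeta$ of $\bF_p^\times$. Primitive elements exist, and they lie outside $\cT_5$. If $x$ is primitive, the triples with first coordinate $x$ form the hyperbola $(y-\zeta z)(y-\zeta^{-1}z)=\kappa-x^2$, and $\rho_1$ multiplies the two factors by $\zeta^{-1}$ and $\zeta$. So $\rho_1$ is transitive on these triples. When $\kappa\neq4$ they are all large, by Lemma \ref{lem:coxeter}. The same statements hold for $\rho_2$ and a primitive $z$.

A triple is \emph{essential} if it equals $(\tr A,\tr AB,\tr B)$ for a generating pair $(A,B)$ of $\SL_2(\bF_p)$. The group $\operatorname{Out}(F_2)\cong\operatorname{GL}_2(\bZ)$ acts on essential triples. The next result was conjectured in \cite{MW}.

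\begin{theorem}[Chen {\cite[Corollary 1.4]{Che26}}, using \cite{KN}]\label{thm:MW}For every sufficiently large prime $p$ and every $\kappa\in\bF_p\backslash\{4\}$, the essential triples satisfying \eqref{eq:kappa} form a single $\operatorname{Out}(F_2)$-orbit.\end{theorem}

\begin{lemma}\label{lem:triples}The group generated by $\rho_1$ and $\rho_2$ is transitive on large triples with a given $\kappa$.\end{lemma}

\begin{proof}Every triple equals $(\tr A,\tr AB,\tr B)$ for some $A,B\in\SL_2(\bF_p)$ \cite{Mac}. The maps $\rho_1$ and $\rho_2$ are induced by $B\mapsto AB$ and $A\mapsto AB^{-1}$, which generate $\SL_2(\bZ)\subset\operatorname{Out}(F_2)$. Sign changes are induced by negating $A$ or $B$.

Suppose the triple is large. As $\kappa\neq4$, the pair $(A,B)$ is absolutely irreducible. By Dickson's classification of subgroups, either it generates $\SL_2(\bF_p)$ or its projective image is dihedral, $A_4$, $S_4$ or $A_5$. In the dihedral case two coordinates vanish. In the other three cases every equivalent triple has its coordinates in $\cT_5$, so the triple is of Coxeter type by Corollary \ref{cor:small}. Hence large triples are essential.

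The automorphism $A\mapsto A^{-1}$ has determinant $-1$ and sends $(x,y,z)$ to $(x,xz-y,z)$. When $x$ is primitive, these two triples lie in one $\rho_1$-orbit. So the orbit in Theorem \ref{thm:MW} is a single $\SL_2(\bZ)$-orbit.\end{proof}

To pass from triples to bases we must realize every isometry of $\chi$ by mutations. We do so by following closed paths among primitive fibers. The use of such fibers, and of Weil's bound with inclusion--exclusion, comes from \cite{BGS}.

\begin{proposition}\label{prop:three}Any two large bases of a three-dimensional space are equivalent.\end{proposition}

\begin{proof}Let $\cO$ be an orbit of large bases. Let $G$ be the group of isometries of $\chi$ with determinant $1$. Isometries commute with mutations, so $G$ permutes the orbits. Let $H$ be the stabilizer of $\cO$. By Lemma \ref{lem:triples}, every large basis has the same Stokes matrix as some $E\in\cO$, so it equals $\pm gE$ with $g\in G$. It therefore suffices to show $H=G$.

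The group $G$ lies in the centralizer of $-c$ in $\operatorname{SO}(V)\cong\operatorname{PGL}_2(\bF_p)$, and $-c\in H$ by Lemma \ref{lem:c}. The eigenvalues of $-c$ are $1,\mu,\mu^{-1}$, where $(1-\mu)^2=-\kappa\mu$. If $\kappa=0$, then $-c$ is unipotent, and it is not the identity because $\chi$ is not symmetric. It then generates its own centralizer, and we are done.

Assume $\kappa\neq0$, so that $\mu\neq\pm1$. Choose $u\in V\otimes\oF_p$ nonzero with $-cu=\mu u$, and define $\theta(g)$ by $gu=\theta(g)u$. An element $g\in G$ acts on the three eigenlines by $1$, $\theta(g)$ and $\theta(g)^{-1}$. So $\theta$ embeds $G$ in the cyclic group $\bT(\bF_p)$, where $\bT$ is the multiplicative group if $\mu\in\bF_p$ and the norm-one torus of $\bF_{p^2}$ otherwise. We will show that $\theta(H)=\bT(\bF_p)$.

First we produce elements of $H$. Take a solution $(x,y,z)$ of \eqref{eq:kappa} with $x$ and $z$ primitive. By Lemma \ref{lem:triples} it is the triple of some $E=(e_1,e_2,e_3)\in\cO$. Put $y'=xz-y$ and write $u=\sum u_ie_i$. The first two rows of $(S^T-\mu S)u=0$ read
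\[(1-\mu)u_1=\mu(xu_2+yu_3)\quad\text{and}\quad xu_1+(1-\mu)u_2=\mu zu_3.\]
Eliminating $u_2$ gives $(x^2-\kappa)u_1=(y+\mu y')u_3$. Also, $y+y'=xz$ and $yy'=x^2+z^2-\kappa$ give
\begin{equation}\label{eq:norm}(y+\mu y')(y'+\mu y)=\mu(x^2-\kappa)(z^2-\kappa).\end{equation}
It follows that $u_1$ and $u_3$ are nonzero and
\begin{equation}\label{eq:ratio}\frac{\chi(u,e_1)}{\chi(u,e_3)}=\frac{u_1}{\mu u_3}=\frac{y+\mu y'}{\mu(x^2-\kappa)}.\end{equation}
A power of $\rho_1$ takes $E$ to a basis $E'$ with triple $(x,y',z)$ and $e_3'=e_3$. A power of $\rho_2$ takes $E$ to a basis $E''$ with the same triple and $e_1''=e_1$. The isometry $g$ with $gE''=E'$ lies in $H$. Applying \eqref{eq:ratio} to $E$ and to $E'$ yields
\[\theta(g)=\frac{\chi(u,e_1)}{\chi(u,ge_1)}=\frac{\chi(u,e_1)}{\chi(u,e_1')}=\frac{y+\mu y'}{y'+\mu y}\eqqcolon\Theta.\]

Now fix a primitive $x$ and let $z$ vary. Let $C$ be the curve of pairs $(\xi,y)$ that satisfy \eqref{eq:kappa} with $z=\xi+\xi^{-1}$ and $z^2\neq\kappa$. Replacing $\mu$ with $\mu^{-1}$ inverts $\Theta$, so $\Theta$ is a morphism $C\to\bT$ defined over $\bF_p$. The discriminant of \eqref{eq:kappa} in $y$ is $(x^2-4)(z^2-4)+4(\kappa-4)$, which is nonzero when $z^2=4$ and when $z^2=\kappa$. Thus on the smooth conic of pairs $(y,z)$, the functions $z^2-4$ and $z^2-\kappa$ have simple zeros, and $z$ has simple poles. Consequently $C$ is a geometrically irreducible double cover of the conic, unramified where $z=\infty$ or $z^2=\kappa$. On its smooth completion, $\xi$ has a simple zero. By \eqref{eq:norm}, the function $\Theta$ has order $\pm1$ at the points with $z^2=\kappa$, where $\xi$ is a unit.

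Let $m\mid p-1$, and let $\ell$ divide $|\bT(\bF_p)|$. Adjoin an $m^\text{th}$ root of $\xi$, and then an $\ell^\text{th}$ root of $\Theta$ in $\bT$. Each step is totally ramified somewhere, so the resulting cover of $C$ is geometrically irreducible of degree $m\ell$. It is tame with $O(1)$ branch points, so its genus is $O(m\ell)$. By Weil's bound, the number of points of $C(\bF_p)$ with $\xi\in(\bF_p^\times)^m$ and $\Theta\in\bT(\bF_p)^\ell$ is $p/(m\ell)+O(\sqrt p)$. Inclusion--exclusion over squarefree $m$ shows that the number of points where $\xi$ generates $\bF_p^\times$ and $\Theta\in\bT(\bF_p)^\ell$ is
\[\frac{\varphi(p-1)}{\ell}+O(p^{2/3}),\]
where $\varphi$ is Euler's function. Compare $\ell=1$ with a prime $\ell$. Since $\varphi(p-1)\gg p^{3/4}$, there is a point with $z$ primitive and $\Theta\notin\bT(\bF_p)^\ell$. So $\theta(H)$ lies in no maximal subgroup of $\bT(\bF_p)$.\end{proof}

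\section{Large subsequences}\label{sec:6}

A subsequence of an exceptional basis is an exceptional basis of its span, so it makes sense to ask whether it is large.

\begin{proposition}\label{prop:triple}Every large basis is equivalent to one with a large subsequence of length three.\end{proposition}

\begin{proof}By Corollary \ref{cor:small} we may assume $x=(e_1,e_2)\notin\cT_{50}$. Then $x=\zeta+\zeta^{-1}$ with $\zeta$ of order greater than $50$, and the plane $P$ spanned by $e_1$ and $e_2$ has rank $2$. For $j\geq3$ write $e_j=p_j+q_j$, with $p_j\in P$ and $q_j$ orthogonal to $P$. Let $J$ be the set of $j\geq 3$ with $p_j\neq0$. If $(q_j,q_j)\neq0$ for some $j\in J$, then $(e_1,e_2,e_j)$ is large by Lemma \ref{lem:coxeter}. So assume that $(q_j,q_j)=0$, and hence $(p_j,p_j)=2$, for all $j\in J$.

There are distinct indices $j\in J$ and $k\geq3$ with $b\coloneqq(q_j,q_k)\neq0$. If $J\neq\{3,\dots,n\}$, this follows from indecomposability, with $k\notin J$. Otherwise it follows because the rank exceeds $2$.

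Repeatedly applying $\rho_1$ to the first two vectors replaces $e_1$ with $u_i=\zeta^iw+\zeta^{-i}w'$ for $i\in\bZ$. Since $(u_i,u_i)=2$ for all $i$, the vectors $w$ and $w'$ span the two isotropic lines of $P\otimes\oF_p$. Consider the subsequence formed by $u_i$, $e_j$ and $e_k$. Its entries are
\[\alpha=(u_i,p_j),\qquad\alpha'=(u_i,p_k)\qquad\text{and}\qquad\gamma+b,\quad\text{where }\gamma=(p_j,p_k).\]
As $p_j$ is not isotropic, $\alpha$ is a combination of $\zeta^i$ and $\zeta^{-i}$ with both coefficients nonzero. The same holds for $\alpha'$ if $k\in J$.

If $k\notin J$, the subsequence has $\kappa=\alpha^2+b^2$. If $k\in J$, the vectors $u_i,p_j,p_k$ are coplanar, so $\alpha^2+\alpha'^2+\gamma^2-\alpha\alpha'\gamma=4$, and the subsequence has $\kappa=4+b(2\gamma+b-\alpha\alpha')$. Either way, $\kappa=4$ for at most four values of $\zeta^i$. At most $22$ values give $\alpha\in\cT_5$, and when $k\in J$ at most two give $\alpha'=0$. Some value of $\zeta^i$ avoids all of these. For that value the subsequence is indecomposable of rank $3$ with an entry outside $\cT_5$, so it is large.\end{proof}

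\begin{corollary}\label{cor:drop}If $n\geq4$, every large basis is equivalent to a basis $(F,v)$ with $F$ large and $v$ good.\end{corollary}

\begin{proof}Start from a large subsequence of length three. Since the graph of the basis is connected, we can add vectors one at a time to obtain an indecomposable subsequence $F$ of length $n-1$. It has rank at least $3$. It is not of Coxeter type, because that property passes to subsequences. Move $F$ to the front, and let $v$ be the last vector. Then $v^\perp$ is admissible because $F$ is large, and $v$ is not orthogonal to $v^\perp$ because $(F,v)$ is indecomposable.\end{proof}

\section{Induction on the dimension}\label{sec:7}

We need two elementary counts. First, an $m$-dimensional space contains at most $2p^{m-1}$ unit vectors, and it contains $p^{m-1}+O(p^{m-2})$ of them if its rank is at least $2$. Second, a nonzero linear or quadratic form vanishes on only $O(p^{m-2})$ unit vectors. Indeed, its zero set is a cone with at most $2p^{m-1}$ points, and a line through the origin carries at most two unit vectors.

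\begin{lemma}\label{lem:Delta}Let $V$ have rank $r$. There is a nonzero quadratic form $\Delta_V$ on the dual space $V^*$ such that $\ker f$ has rank $\min(r,n-1)$ whenever $\Delta_V(f)\neq0$. If $n\geq3$ and $v$ is a unit vector, then $u\mapsto\Delta_V(\chi(\,\cdot\,,u))$ does not vanish identically on $v^\perp$.\end{lemma}

\begin{proof}If the radical contains a vector $x\neq0$, take $\Delta_V(f)=f(x)^2$. The equation $\chi(x,v^\perp)=0$ would make $x$ a multiple of $v$, which is impossible since $(v,v)=2$. If the radical is zero, write $f=(y,\cdot\,)$ and take $\Delta_V(f)=(y,y)$. This form is nondegenerate, so it cannot vanish on a subspace of dimension $n-1>n/2$.\end{proof}

\begin{lemma}\label{lem:good}If $V$ is admissible and $n\geq3$, all but $O(p^{n-2})$ unit vectors are good.\end{lemma}

\begin{proof}For every unit vector $v$, the determinant of $\chi$ on $v^\perp$ is a nonzero square. If $v$ is orthogonal to $v^\perp$, then $(v,\cdot\,)=2\chi(v,\cdot\,)$, which says $\omega(v,\cdot\,)=0$. This confines $v$ to a proper subspace. Next observe that the linear map $v\mapsto\omega\wedge\chi(v,\cdot\,)$ is nonzero, because $\omega\neq0$ and $n\geq3$.

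Suppose $n\geq4$. If $\omega$ vanishes on $v^\perp$, then $v$ is in the kernel of this map. If $v^\perp$ has rank less than $3$, then $\Delta_V(\chi(v,\cdot\,))=0$. Each condition excludes $O(p^{n-2})$ unit vectors.

Suppose $n=3$. Fix a volume form $\operatorname{vol}$ that takes the value $\pm1$ on every basis with $\det\chi=1$, and write $\omega\wedge\chi(v,\cdot\,)=l(v)\operatorname{vol}$. For a basis $w_1,w_2$ of $v^\perp$ with $\det\chi=1$, evaluation on $(w_1,w_2,v)$ gives $\omega(w_1,w_2)=\pm l(v)$. So $v^\perp$ is admissible unless $l(v)^2-s^2\chi(v,v)=0$ for some $s\in\cT_5\cap\bF_p$. These quadratic forms are nonzero because $l\neq0$ and $V$ has rank $3$.\end{proof}

\begin{corollary}\label{cor:exist}Every admissible space has an indecomposable exceptional basis with an entry outside $\cT_5$. If $n\geq3$, this basis is large.\end{corollary}

\begin{proof}Let $n=2$, and put $x=\omega(w_1,w_2)$ as in Definition \ref{def:admissible}. The symmetric form has determinant $4-x^2\neq0$, so there is a unit vector $v$. The line $v^\perp$ has square determinant, so it also contains a unit vector. The resulting basis has entry $\pm x$. For $n\geq3$, choose a good vector $v$ and append it to the basis of $v^\perp$ provided by induction. The last claim is Lemma \ref{lem:coxeter}.\end{proof}

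For the rest of the section let $V$ be admissible with $n\geq4$, and assume Theorem \ref{thm:main} in dimension $n-1$. For a good vector $v$, the bases $(F,v)$ with $F$ a large basis of $v^\perp$ exist by Corollary \ref{cor:exist} and lie in one orbit $\cO(v)$. That orbit also contains $(v,F)$ for every large basis $F$ of $\lperp{v}$.

\begin{lemma}\label{lem:link}Let $v$ be good. All but $O(p^{n-3})$ unit vectors $u\in v^\perp$ are good and satisfy $\cO(u)=\cO(v)$. The same is true with $\lperp{v}$ in place of $v^\perp$.\end{lemma}

\begin{proof}By transposition it suffices to prove the first statement. Put $U=v^\perp$, and for a unit vector $u\in U$ put $W=U\cap\lperp{u}$. We impose three conditions on $u$:
\begin{enumerate}[label=(\roman*)]
\item $u$ is good as a vector of $U$,
\item $\lperp{u}$ has rank at least $3$,
\item and $v$ is not orthogonal to $W$.
\end{enumerate}
By Lemmas \ref{lem:good} and \ref{lem:Delta}, conditions (i) and (ii) exclude $O(p^{n-3})$ vectors. Condition (iii) fails only if $\chi(\,\cdot\,,u)$ is proportional on $U$ to the nonzero functional $(\,\cdot\,,v)$. This excludes at most two more.

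For the remaining $u$, the space $W$ is admissible, and neither $u$ nor $v$ is orthogonal to it. Take a basis $F$ of $W$ as in Corollary \ref{cor:exist}. By Lemma \ref{lem:coxeter}, $(u,F)$ is a large basis of $v^\perp$ and $(F,v)$ is a large basis of $\lperp{u}$. So $u$ is good in $V$, and the basis $(u,F,v)$ belongs to both $\cO(u)$ and $\cO(v)$.\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]There are no large bases if $n\leq2$, and the case $n=3$ is Proposition \ref{prop:three}. Let $n\geq4$ and keep the assumptions above. By Corollary \ref{cor:drop}, it suffices to show that $\cO(v)$ is the same for all good $v$.

Fix a good $v$ and put $U=v^\perp$. Let $X_v$ be the set of good vectors $v'$ with $\cO(v')=\cO(v)$. We count pairs $(u,v')$ in which $v'\in X_v$ and $u$ is a unit vector in $U\cap v'^{\perp}$. Note that $u\in v'^\perp$ means $v'\in\lperp{u}$. Applying Lemma \ref{lem:link} to $v$ and then to $u$ shows that there are at least
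\[p^{2n-4}-O(p^{2n-5})\]
such pairs.

For an upper bound, consider $v'\mapsto\Delta_U(\chi(v',\cdot\,)|_U)$, which is a nonzero quadratic form on $V$. If it does not vanish at $v'$, then $U\cap v'^\perp$ has dimension $n-2$ and rank at least $2$, so $v'$ occurs in $p^{n-3}+O(p^{n-4})$ pairs. It vanishes at $O(p^{n-2})$ unit vectors. Each of those other than $\pm v$ occurs in at most $2p^{n-3}$ pairs, and $\pm v$ occur in $O(p^{n-2})$ pairs. So the number of pairs is at most
\[|X_v|\big(p^{n-3}+O(p^{n-4})\big)+O(p^{2n-5}).\]

Comparing the two bounds gives $|X_v|\geq p^{n-1}-O(p^{n-2})$. Once $p$ exceeds an absolute constant, $X_v$ therefore contains more than half of the unit vectors of $V$. Any two of the sets $X_v$ then intersect, so the orbits $\cO(v)$ coincide.\end{proof}

\begin{thebibliography}{MW13}

\bibitem[Bar91]{Bar} A. Baragar, \emph{The Markoff equation and equations of Hurwitz}, Ph.D. thesis, Brown University, 1991.

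\bibitem[Bes03]{Bes} D. Bessis, The dual braid monoid, \emph{Ann. Sci. \'Ecole Norm. Sup.} 36 (2003), 647--683.

\bibitem[BP94]{BP} A. Bondal and A. Polishchuk, Homological properties of associative algebras: the method of helices, \emph{Russian Acad. Sci. Izv. Math.} 42 (1994), 219--260.

\bibitem[BGS26]{BGS} J. Bourgain, A. Gamburd and P. Sarnak, Strong approximation and Diophantine properties of Markoff triples, \emph{J. Amer. Math. Soc.} 39 (2026), 177--204.

\bibitem[CV93]{CV} S. Cecotti and C. Vafa, On classification of $N=2$ supersymmetric theories, \emph{Comm. Math. Phys.} 158 (1993), 569--644.

\bibitem[CHS23]{CHS} W. Chang, F. Haiden and S. Schroll, Braid group actions on branched coverings and full exceptional sequences, arXiv:2301.04398.

\bibitem[Che24]{Che24} W. Y. Chen, Nonabelian level structures, Nielsen equivalence, and Markoff triples, \emph{Ann. of Math.} 199 (2024), 301--443.

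\bibitem[Che26]{Che26} W. Y. Chen, Stable reduction and large Nielsen orbits on generalized Markoff surfaces, arXiv:2610.16407.

\bibitem[Dub96]{Dub} B. Dubrovin, Geometry of 2D topological field theories, in \emph{Integrable systems and quantum groups}, Lecture Notes in Math. 1620, Springer, 1996, 120--348.

\bibitem[DM00]{DM} B. Dubrovin and M. Mazzocco, Monodromy of certain Painlev\'e-VI transcendents and reflection groups, \emph{Invent. Math.} 141 (2000), 55--147.

\bibitem[FW24]{FW} Y.-W. Fan and J. P. Whang, Stokes matrices and exceptional isomorphisms, \emph{Math. Ann.} (2024).

\bibitem[FV91]{FV} M. Fried and H. V\"olklein, The inverse Galois problem and rational points on moduli spaces, \emph{Math. Ann.} 290 (1991), 771--800.

\bibitem[Gor94]{Gor} A. Gorodentsev, Non-symmetric orthogonal geometry of Grothendieck rings of coherent sheaves on projective spaces, arXiv:alg-geom/9409005.

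\bibitem[Jab26]{Jab} E. Jabara, Connectivity of Markoff graphs modulo primes, arXiv:2612.36937.

\bibitem[Jia26]{Jia} M. Jiang, An explicit uniform connectivity bound for generalized Markoff graphs, arXiv:2611.24452.

\bibitem[KN26]{KN} N. Kingsbury-Neuschotz, Strong approximation for the relative character variety of the four-times punctured sphere, arXiv:2603.04096.

\bibitem[Klu88]{Klu} P. Kluitmann, Hurwitz action and finite quotients of braid groups, in \emph{Braids}, Contemp. Math. 78, Amer. Math. Soc., 1988, 299--325.

\bibitem[Mac69]{Mac} A. M. Macbeath, Generators of the linear fractional groups, in \emph{Number theory}, Proc. Sympos. Pure Math. 12, Amer. Math. Soc., 1969, 14--32.

\bibitem[Mar25]{Mar} D. E. Martin, Markoff triples and Nielsen equivalence in $\SL_2(\bF_p)$, arXiv:2510.07577.

\bibitem[MW13]{MW} D. McCullough and M. Wanderley, Nielsen equivalence of generating pairs of $\SL(2,q)$, \emph{Glasg. Math. J.} 55 (2013), 481--509.

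\bibitem[Mic06]{Mic} J. Michel, Hurwitz action on tuples of Euclidean reflections, \emph{J. Algebra} 295 (2006), 289--292.

\bibitem[Nog91]{Nog} D. Nogin, Helices of period four and Markov-type equations, \emph{Math. USSR-Izv.} 37 (1991), 209--226.

\bibitem[Ste04]{Ste} A. Stefanov, Finite orbits of the braid group action on sets of reflections, arXiv:math-ph/0409026.

\bibitem[Wal63]{Wal} G. E. Wall, On the conjugacy classes in the unitary, symplectic and orthogonal groups, \emph{J. Austral. Math. Soc.} 3 (1963), 1--62.

\end{thebibliography}

\end{document}
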